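\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}

\newcommand{\frakb}{\mathfrak{b}}
\newcommand{\frakc}{\mathfrak{c}}
\newcommand{\frakd}{\mathfrak{d}}
\newcommand{\frakr}{\mathfrak{r}}
\newcommand{\fraks}{\mathfrak{s}}
\newcommand{\fraku}{\mathfrak{u}}
\newcommand{\sI}{\mathfrak{s}_{\mathrm{game}}^{\mathrm{I}}}
\newcommand{\sIstar}{\mathfrak{s}_{\mathrm{game}^\ast}^{\mathrm{I}}}
\newcommand{\sIwstar}{\mathfrak{s}_{\mathrm{game}^{\ast\ast}}^{\mathrm{I}}}
\newcommand{\non}{\operatorname{non}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\otp}{\operatorname{otp}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\on}{\mathord{\upharpoonright}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\PP}{\mathbb{P}}

\theoremstyle{definition}
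\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainlem}[thm]{Main Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}{Question}
\newtheorem{teorema}{Theorem}
\renewcommand{\theteorema}{\Alph{teorema}}

\title{The splitting number can be arbitrarily far above\\ the reaping number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compare the splitting number $\fraks$ and its game-theoretic variants with the reaping number $\frakr$. The known models of $\frakr<\fraks$ come from countable support iterations, and their continuum has size $\aleph_2$. We show that the gap can be arbitrarily large: if $V=L$ and $\lambda\geq\aleph_2$ is regular, then a cardinal-preserving forcing yields $\frakr=\fraku=\aleph_1$ and $\fraks=\frakc=\lambda$. Moreover, the extension has both a simple $P_{\aleph_1}$-point and a simple $P_\lambda$-point, and it has exactly two near-coherence classes of ultrafilters. The forcing is not an iteration. It is guided by a coherent system of idempotent ultrafilters, which we construct in ZFC.
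\end{abstract}

\section{Introduction}\label{sec:intro}

How far can the splitting number exceed its dual? A set $A\subseteq\omega$ \emph{splits} an infinite set $x$ if both $x\cap A$ and $x\setminus A$ are infinite. The splitting number $\fraks$ is the least number of sets needed to split every infinite set. The reaping number $\frakr$ is the least size of a family of infinite sets whose members cannot all be split by a single set.

Cruz Chapital, Goto, Hayashi and Yamazoe \cite{CGHY} turned splitting into infinite games and obtained cardinals
\[
\fraks\leq\sI\leq\sIstar\leq\sIwstar\leq\non(\mathcal M).
\]
They separated some of these by finite support iterations (see also \cite{Yam}) and asked about the dual cardinals. Such iterations add Cohen reals cofinally often and force $\non(\mathcal M)\leq\cov(\mathcal M)\leq\frakr$. Thus all the numbers above are at most $\frakr$ in their models. The same applies to the models of Blass and Shelah \cite{BS89} in which the ultrafilter number $\fraku$ is far below $\frakd$.

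The consistency of $\frakr<\fraks$, in fact of $\fraku<\fraks$, is due to Blass and Shelah \cite{BS87}. It is closely related to the following notion.

\begin{defi}
For a regular uncountable $\kappa$, a \emph{simple $P_\kappa$-point} is a non-principal ultrafilter on $\omega$ generated by a $\subseteq^*$-decreasing sequence of length $\kappa$.
\end{defi}

Nyikos asked whether simple P-points of two different characters can coexist. The argument offered in \cite{BS87} turned out to be flawed, and Br\"auninger and Mildenberger \cite{BrM} settled the question for the characters $\aleph_1$ and $\aleph_2$. Both papers use countable support iterations, which cannot make the continuum larger than $\aleph_2$. As far as we know, $\frakc=\aleph_2$ holds in every previous model of $\frakr<\fraks$, and even the consistency of $\frakr^+<\fraks$ was open. We remove this restriction.

\begin{teorema}[Theorem \ref{thm:main}]
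Assume $V=L$, and let $\lambda\geq\aleph_2$ be regular. Some cardinal-preserving poset forces
\[
\frakb=\frakr=\fraku=\aleph_1\quad\text{and}\quad\fraks=\frakd=\frakc=\lambda,
\]
and forces that there are a simple $P_{\aleph_1}$-point and a simple $P_\lambda$-point.
\end{teorema}

Two ultrafilters are \emph{nearly coherent} if they have the same image under some finite-to-one function. The same model gives:

\begin{teorema}[Corollary \ref{cor:games}]
The following is consistent with $\frakc$ arbitrarily large. There are exactly two near-coherence classes of non-principal ultrafilters on $\omega$, we have $\sI=\sIstar=\sIwstar=\frakc$, and the four dual cardinals of \cite[Section 4]{CGHY} all equal $\aleph_1$.
\end{teorema}

The forcing adds a tower $\langle x_\beta:\beta<\lambda\rangle$ and a further $\aleph_1$ infinite sets. Each real of the extension will fail to split some member of the tower, and will also fail to split one of the $\aleph_1$ sets. A condition involves countably many coordinates and grows by finite steps, which are typical for an idempotent ultrafilter.

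In Section \ref{sec:ZFC} we construct these ultrafilters. Their main property is coherence: erasing some coordinates from a typical step leaves a typical step. In Section \ref{sec:consistency} we define the forcing. Coherence allows us to amalgamate two isomorphic conditions even if their common coordinates lie above the ones where they differ. This gives the $\aleph_2$-chain condition for every $\lambda$.

Several ingredients have predecessors. Our nested idempotents are relatives of those in Gowers' theorem \cite{Gow} and in Lupini's extension of it \cite{Lup}. The conditions resemble those of Laver forcing with an ultrafilter. Proving a chain condition by amalgamating isomorphic conditions is in the spirit of \cite[Chapter VIII]{She}.

We close this section with some conventions. For the classical cardinal invariants, see \cite{Bla}. If $X$ is an ultrafilter, ``for $X$-most $w$'' means that the set of such $w$ belongs to $X$; the members of $X$ are called \emph{large}. We fix a non-principal ultrafilter $\W$ on $\omega$. We use the Ellis--Numakura lemma \cite[Theorem 2.5]{HS}: a compact Hausdorff semigroup in which all maps $X\mapsto XZ$ are continuous has an idempotent.

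\section{ZFC results}\label{sec:ZFC}

Let $\T$ be a set of objects called \emph{types}. Each type $J$ has a length $|J|$ with $0<|J|<\omega_1$, and there is a distinguished type $\bullet$ of length $1$. Let $U$ be a countable set of \emph{side coordinates}, none of which is an ordinal.

\begin{defi}
\begin{enumerate}
\item A \emph{list} is a finite, possibly empty, sequence $s=J_1\cdots J_m$ of types. Its length $|s|=|J_1|+\dots+|J_m|$ is divided into $m$ intervals, the \emph{blocks} of $s$. The minimum of a block is a \emph{head}. A \emph{cut} is a head or $|s|$.
\item A \emph{word} $w$ from $s$ consists of a finite subset of $(|s|\cup U)\times\omega$, its \emph{content}, and an \emph{output} list $w^+$. We require that $|w^+|=|s|$, that every cut of $s$ is a cut of $w^+$, and that blocks of type $\bullet$ keep this type. We write $w(i)$ for the set of $n$ such that $(i,n)$ is in the content. The \emph{empty word} has no content and has output $s$.
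\item If $v$ is a word from $w^+$, then $wv$ is the word from $s$ with $(wv)(i)=w(i)\cup v(i)$ and output $v^+$. Put $w^{-1}Y=\{v:wv\in Y\}$.
\item If $D$ is a union of blocks of $s$, then $s\on D$ and $w\on D$ are obtained by erasing the other blocks and renumbering. Side coordinates are kept. If $\alpha$ is a cut of $s$, we also regard a word from $s\on\alpha$ as a word from $s$ which does nothing from $\alpha$ on.
\end{enumerate}
\end{defi}

For $\alpha<\omega_1$, let $\K_\alpha$ be the set of all maps $X$ which assign to each list $s$ with a cut at $\alpha$ an ultrafilter $X(s)$ on the words from $s$. We call these maps \emph{kernels}, and multiply them by
\[
Y\in(XZ)(s)\iff\{w:w^{-1}Y\in Z(w^+)\}\in X(s).
\]
In the product topology, $\K_\alpha$ is a compact Hausdorff semigroup in which the maps $X\mapsto XZ$ are continuous. We say that $X$ \emph{works below} $\alpha$ if $X(s)=X(s\on\alpha)$ for all $s$. Such kernels form a closed subsemigroup of $\K_\alpha$.

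\begin{defi}
A \emph{system} is a member $X$ of $\K_0$, so it is defined on all lists. For a cut $\gamma$ of $s$, put $X_\gamma(s)=X(s\on\gamma)$.
\begin{enumerate}
\item $X$ is \emph{coherent} if $w\mapsto w\on D$ sends $X(s)$ to $X(s\on D)$ whenever $D$ is a union of blocks of $s$.
\item $X$ is \emph{neutral} if the following hold for every $s$.
\begin{itemize}
\item[(N1)] $(X_\gamma X)(s)=X(s)$ for each cut $\gamma$ of $s$. In particular, $XX=X$.
\item[(N2)] If $Y\in X(s)$, then $X$-most $w$ satisfy $w^{-1}Y\in X_\gamma(w^+)$ for all cuts $\gamma$ of $w^+$.
\end{itemize}
\item A set $Y$ of words from $s$ is \emph{$X$-stable} if $w^{-1}Y\in X_\gamma(w^+)$ for all $w\in Y$ and all cuts $\gamma$ of $w^+$.
\end{enumerate}
\end{defi}

\begin{lem}\label{lem:stable}
If $X$ is neutral, then every $Y\in X(s)$ has an $X$-stable subset in $X(s)$.
\end{lem}
\begin{proof}
Let $Y'$ consist of the $w\in Y$ such that $w^{-1}Y\in X_\gamma(w^+)$ for all cuts $\gamma$ of $w^+$. It is large by (N2). Fix $w\in Y'$ and a cut $\gamma$ of $w^+$. For $X_\gamma$-most $v$ we have $wv\in Y$, and $(wv)^{-1}Y\in X_{\gamma'}(v^+)$ for each cut $\gamma'$ of $v^+$. For $\gamma'\leq\gamma$ this is (N2) at $w^+\on\gamma$. A cut $\gamma'>\gamma$ is one of the finitely many cuts of $w^+$, and (N1) at $w^+\on\gamma'$ applies. Thus $wv\in Y'$.
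\end{proof}

We need to choose idempotents uniformly.

\begin{lem}\label{lem:bar}
There is an operation $X\mapsto\overline X$ on each $\K_\alpha$ such that $\overline XX\overline X=\overline X$, and such that every closed subsemigroup of $\K_\alpha\times\K_\gamma$ containing $(X,Z)$ contains $(\overline X,\overline Z)$.
\end{lem}
\begin{proof}
Form the product with one factor $\K_\alpha$ for each pair $(\alpha,X)$ with $X\in\K_\alpha$. Let $\tau$ be its element with entry $X$ at $(\alpha,X)$, and let $S$ be the least closed subsemigroup containing $\tau$. The compact semigroup $S\tau$ has an idempotent $\sigma\tau$ with $\sigma\in S$. Then $g=\sigma\tau\sigma\in S$ satisfies $g\tau g=g$. Let $\overline X$ be the entry of $g$ at $(\alpha,X)$.
\end{proof}

In particular, $\overline X$ lies in every closed subsemigroup containing $X$.

\begin{defi}\label{def:Phi}
Let $L$ be a coherent system. We define kernels $A^\alpha,B^\alpha,P_\alpha,W^\alpha\in\K_\alpha$ by recursion on $\alpha$. Put $A^0=L$. For $\alpha>0$, let $\alpha^-$ be the largest cut of $s$ below $\alpha$ (it depends on $s$), and put
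\[
F^\alpha(s)=W^{\alpha^-}(s),\qquad G^\alpha(s)=P_{\alpha^-}(s),\qquad A^\alpha=F^\alpha G^\alpha .
\]
For every $\alpha$, put
\[
B^\alpha(s)=A^\alpha(s\on\alpha),\qquad P_\alpha=B^\alpha\overline{B^\alpha},\qquad W^\alpha=P_\alpha A^\alpha\overline{B^\alpha}.
\]
Finally, $\Phi(L)$ is the system $P$ with $P(s)=P_{|s|}(s)$.
\end{defi}

The kernels $B^\alpha$, $\overline{B^\alpha}$ and $P_\alpha$ work below $\alpha$. Hence $P_\alpha(s)=P(s\on\alpha)$, in agreement with our notation for systems. Lemma \ref{lem:bar} gives
\begin{equation}\label{eq:absorb}
P_\alpha P_\alpha=P_\alpha,\qquad P_\alpha W^\alpha=W^\alpha=W^\alpha P_\alpha,\qquad W^\alpha(s)=P(s)\ \text{ if }|s|=\alpha .
\end{equation}
Informally, $W^\alpha$ performs a single $L$-step from $\alpha$ on, and surrounds it by lower steps so that the part below $\alpha$ becomes a $P$-step. Until the end of Lemma \ref{lem:sim}, $L$ is a coherent system and $P=\Phi(L)$.

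\begin{thm}\label{thm:Phi}
$P$ is coherent and neutral.
\end{thm}
\begin{proof}
\textit{Coherence.} Fix a finite union $D$ of intervals, and consider only the lists $s$ such that $D\cap|s|$ is a union of blocks. Write $\pi$ for restriction to $D$, and put $\pi\alpha=\otp(D\cap\alpha)$. Say that $X\in\K_\alpha$ \emph{projects to} $Z\in\K_{\pi\alpha}$ if $\pi$ always sends $X(s)$ to $Z(\pi s)$. These pairs $(X,Z)$ form a closed subsemigroup, so $\overline X$ then projects to $\overline Z$. We show by induction that $W^\alpha$ projects to $W^{\pi\alpha}$. By \eqref{eq:absorb}, this implies that $P_\alpha$ projects to $P_{\pi\alpha}$.

Suppose $\alpha=0$ or $D$ contains a final segment of $\alpha$. Then $A^\alpha$ projects to $A^{\pi\alpha}$, by the coherence of $L$ or by the induction hypothesis, respectively. The same follows for $B^\alpha$, $\overline{B^\alpha}$ and $W^\alpha$.

Otherwise the last block below $\alpha$ is always erased, so $\pi\alpha^-=\pi\alpha=:\gamma$. Then $A^\alpha$ projects to $W^\gamma P_\gamma=W^\gamma$, and $B^\alpha$ projects to the idempotent $P_\gamma$. So does $\overline{B^\alpha}$. Hence $W^\alpha$ projects to $P_\gamma W^\gamma P_\gamma=W^\gamma$.

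\textit{(N1).} We show by induction on $\alpha$ that $(P_\gamma W^\alpha)(s)=W^\alpha(s)$ for cuts $\gamma\leq\alpha$ of $s$. For $\gamma=\alpha$ use \eqref{eq:absorb}. If $\gamma<\alpha$, then a word from $s\on\gamma$ does not change $\alpha^-$. By the induction hypothesis, $P_\gamma$ is absorbed on the left by $F^\alpha$ at $s\on\alpha$, and hence by $B^\alpha$ at $s$. Since $B^\alpha$ is the first factor of $W^\alpha$, we are done.

\textit{(N2).} We use induction on $\alpha=|s|$. For the cut $\gamma=\alpha$, use the idempotence of $P_\alpha$. For the other cuts, let $\mathcal I$ be the set of $X\in\K_\alpha$ with the following property: whenever $|s|=\alpha$ and $Y\in X(s)$, $X$-most $w$ satisfy $w^{-1}Y\in P_\gamma(w^+)$ for all cuts $\gamma<\alpha$ of $w^+$. This is a closed left ideal. It contains $G^\alpha$ by the induction hypothesis, so it contains $B^\alpha$, $\overline{B^\alpha}$ and $P_\alpha$.
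\end{proof}

The next three lemmas transfer properties from $L$ to $P$.

\begin{lem}\label{lem:inv}
Let $Y_1\subseteq Y_0$ be $L$-stable sets of words from $s$. Suppose that $Y_0$ contains the empty word and that $w^{-1}Y_1\in L(w^+)$ for all $w\in Y_0$. Then $Y_1\in P(s)$.
\end{lem}
\begin{proof}
Say that $X$ \emph{preserves} $Y$ if $w^{-1}Y\in X(w^+)$ whenever $w\in Y$ and $X(w^+)$ is defined. The kernels in $\K_\alpha$ which preserve $Y$ form a closed subsemigroup. We show by induction on $\alpha$:
\begin{itemize}
\item for every $\gamma\geq\alpha$, the map $t\mapsto W^\alpha(t\on\gamma)$ preserves $Y_0$ and $Y_1$;
\item $w^{-1}Y_1\in W^\alpha(w^+)$ whenever $w\in Y_0$ and $\alpha$ is a cut of $w^+$.
\end{itemize}
Both statements hold with $A^\alpha$ in place of $W^\alpha$, by assumption if $\alpha=0$ and by the induction hypothesis otherwise. Hence $B^\alpha$, $\overline{B^\alpha}$ and $P_\alpha$ preserve both sets, and the statements for $W^\alpha$ follow. Now take $\alpha=|s|$ and the empty word.
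\end{proof}

\begin{defi}
Consider lists of the form $t\bullet$ with $|t|=\beta$. Let $M$ assign to $t$ an ultrafilter $M(t)$ on the pairs $(v,n)$, where $v$ is a word from $t$ and $n<\omega$. A kernel $X$ has \emph{mark} $M$ if, whenever $X(t\bullet)$ is defined and $Z\in M(t)$, $X$-most words $w$ from $t\bullet$ satisfy
\[
\emptyset\neq\{(w\on\beta,n):n\in w(\beta)\}\subseteq Z .
\]
A system is \emph{legal} if it has a mark for every $\beta$.
\end{defi}

Thus all the integers which a typical word puts into the top coordinate look alike from below. This will produce unsplit sets.

\begin{lem}\label{lem:legal}
If $L$ is legal, then so is $P$.
\end{lem}
\begin{proof}
Fix $\beta$. For a kernel $Z$ which works below $\beta$, define $ZM$ and $MZ$ by multiplying the word $v$ in $(v,n)$ on the left or on the right, with the same order of limits as for kernels. If $X$ has mark $M$, then $ZX$ has mark $ZM$. Also $XZ$ has mark $MZ$, because each $w(\beta)$ is finite. By induction, $A^\alpha$ and $W^\alpha$ have marks for all $\alpha\leq\beta$.

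If $M_0$ is a mark of $A^\beta$, then $M=P_\beta M_0\overline{B^\beta}$ is a mark of $W^\beta$, and $P_\beta M=M=MP_\beta$. Consequently the kernels which have mark $M$, and whose restriction to $\beta$ is $P_\beta$, form a closed semigroup. It contains $W^\beta$, by the proof of coherence. On our lists, $B^{\beta+1}=W^\beta P_\beta=W^\beta$. So this semigroup contains $P_{\beta+1}$.
\end{proof}

\begin{defi}
\begin{enumerate}
\item A \emph{link} is a triple $(J,e,t)$, where $J$ is a type, $t$ is a list, and $e\colon|t|\to|J|$ is increasing. We call $J$ its source and $t$ its target.
\item For a set $R$ of links, $s\to^R_et$ means that $s=J_1\cdots J_m$, $t=t_1\cdots t_m$, and $e\colon|t|\to|s|$ is the ordered sum of maps $e_i$, where for each $i$ either $t_i$ is empty or $(J_i,e_i,t_i)\in R$. The relation is \emph{strict} if $e$ sends heads to heads.
\item Let $Q$ be a system on a subset of the types and a subset $U'$ of the side coordinates, and let the targets of $R$ be lists of these types. If $s\to^R_et$, a word $w$ from $s$ \emph{matches} a word $v$ from $t$ if $v(\beta)=w(e(\beta))$ for $\beta<|t|$, $v(i)=w(i)$ for $i\in U'$, and $w^+\to^R_ev^+$ strictly.
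\item A system $X$ \emph{simulates $Q$ along $R$} if, whenever $s\to^R_et$ and $Y\in Q(t)$, $X$-most words from $s$ match a member of $Y$.
\end{enumerate}
\end{defi}

If $s\to^R_et$, then every cut $\alpha$ of $s$ corresponds to the cut $\otp(e^{-1}[\alpha])$ of $t$.

\begin{lem}\label{lem:sim}
If $Q$ is neutral and $L$ simulates $Q$ along $R$, then so does $P$.
\end{lem}
\begin{proof}
We show by induction that $W^\alpha$ simulates $Q$ on the lists with a cut at $\alpha$. We first check this for $A^\alpha$, where we may assume $\alpha>0$. Let $s\to_e^Rt$ and $Y\in Q(t)$. By Lemma \ref{lem:stable}, we may assume that $Y$ is $Q$-stable. Then $F^\alpha$-most $w$ match some $v\in Y$. If $\gamma$ is the cut of $v^+$ corresponding to the cut $\alpha^-$ of $w^+$, then $v^{-1}Y\in Q_\gamma(v^+)$. By the induction hypothesis at $w^+\on\alpha^-$, for $G^\alpha$-most $w'$ the word $ww'$ matches a member of $Y$.

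Hence $B^\alpha$ simulates $Q$ on lists of length $\alpha$. Since $QQ=Q$, the kernels with this property form a closed subsemigroup, which therefore contains $\overline{B^\alpha}$ and $P_\alpha$. In $W^\alpha=P_\alpha A^\alpha\overline{B^\alpha}$, the last factor is absorbed by the argument just given. The first factor is absorbed by (N1) for $Q$, at the cut corresponding to $\alpha$.
\end{proof}

We now build a hierarchy in which new types are defined from old ones.

\begin{defi}\label{def:hier}
By recursion on $\xi<\omega_1$ we define increasing sets $\T_\xi$ of types, and systems $L^\xi$ and $K^\xi$ on $\T_\xi$ with side coordinates $U_\xi=\{\su_\zeta:\zeta\leq\xi\}$. At stage $\xi$, the \emph{old} types are $\bullet$ and the members of $\bigcup_{\zeta<\xi}\T_\zeta$.
\begin{enumerate}
\item First we define a system $Q^\xi$ on the old types. A $Q^0$-typical word from $\bullet\cdots\bullet$ puts one and the same $\W$-typical integer into all the heads, and does nothing else. For $\xi>0$, $Q^\xi(s)$ is the limit of $K^\zeta(s)$ along a fixed ultrafilter on $\xi$ containing all final segments. Thus $Q^{\zeta+1}=K^\zeta$.
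\item A \emph{derived family} is a countable set of new types with the following data. For each member $J$ and all but finitely many $m<\omega$, we are given a nonempty list $t_m(J)$ of old types and a countable partial function $\rho_m$ from words from $t_m(J)$ to words from $J$. These words have no side content, and the outputs of the values consist of old types and members of the family. We require:
\begin{itemize}
\item after erasing the side content, $Q^\xi$-most words from $t_m(J)$ lie in $\dom(\rho_m)$;
\item $\rho_m(w)(0)=w(0)$, and every integer put into a coordinate by $\rho_m(w)$ is put into some coordinate by $w$.
\end{itemize}
For an old type $J$, let $t_m(J)=J$ and let $\rho_m$ be the identity.
\item $\T_\xi$ consists of the old types and of disjoint copies of all derived families, one for each isomorphism type.
\item For $s=J_1\cdots J_k$, put $t_m(s)=t_m(J_1)\cdots t_m(J_k)$. An $L^\xi$-typical word from $s$ is obtained as follows. Take a $\W$-typical $m$ and then a $Q^\xi$-typical word from $t_m(s)$. Apply $\rho_m$ on each $t_m(J_i)$, keeping the side content. Then put a $\W$-typical integer into $\su_\xi$. Formally, $L^\xi(s)$ is the corresponding iterated ultrafilter limit.
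\item $K^\xi=\Phi(L^\xi)$.
\end{enumerate}
\end{defi}

Under CH, there are only $\aleph_1$ types altogether.

\begin{lem}\label{lem:hier}
Each $K^\xi$ is coherent, neutral and legal. Moreover:
\begin{enumerate}
\item If $\zeta<\xi$ and $s$ is a $\T_\zeta$-list, then erasing the side coordinates outside $U_\zeta$ sends $K^\xi(s)$ to $K^\zeta(s)$.
\item Let $k<\omega$, let $i$ be a head of $s$ or a member of $U_\xi$, and let $\beta<\beta'$ be heads of $s$. For $K^\xi$-most $w$, all integers in $w$ exceed $k$, $w(i)\neq\emptyset$, and $w(\beta')\subseteq w(\beta)$.
\end{enumerate}
\end{lem}
\begin{proof}
We use induction on $\xi$. Coherence, legality, (1) and (2) hold for $Q^\xi$, apart from the clause on $\su_\xi$. This is clear for $\xi=0$, and all these properties pass to ultrafilter limits. They pass to $L^\xi$ by its definition. For legality, note that $t_m(t\bullet)=t_m(t)\bullet$, so the operations defining $L^\xi$ can be applied to the marks of $Q^\xi$.

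Now Theorem \ref{thm:Phi} and Lemma \ref{lem:legal} apply to $K^\xi$. Item (1) is Lemma \ref{lem:sim} for the set $\id_\zeta$ of identity links $(J,\id,J)$ with $J\in\T_\zeta$. Item (2) follows from Lemma \ref{lem:inv}. For the clause $w(i)\neq\emptyset$, let $Y_1$ be the set it defines and let $Y_0$ contain all words. For each of the other two clauses, let $Y_0=Y_1$ be the set it defines.
\end{proof}

By (1), we can speak of \emph{most words} from a list, meaning $K^\xi$-most for any sufficiently large $\xi$.

\begin{defi}
A \emph{$\zeta$-simulation} is a set $R\supseteq\id_\zeta$ of links whose targets are $\T_\zeta$-lists, such that $K^\xi$ simulates $K^\zeta$ along $R$ for every $\xi\geq\zeta$. We write $s\leq_\zeta t$ \emph{via} $e$ if $s\to^R_et$ for some $\zeta$-simulation $R$. Let $R\circ R'$ be the set of links $(J,e'e,t)$ such that $(J,e',t')\in R'$ and $t'\to_e^Rt$ for some $t'$.
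\end{defi}

\begin{lem}\label{lem:simulations}
\begin{enumerate}
\item $\id_\zeta$ is a $\zeta$-simulation.
\item If $R$ is a $\zeta$-simulation, $R'$ is a $\zeta'$-simulation and $\zeta\leq\zeta'$, then $R\circ R'$ is a $\zeta$-simulation. Hence $s''\leq_{\zeta'}s'\leq_\zeta s$ implies $s''\leq_\zeta s$ via the composite map.
\item Let $\zeta<\xi$, and let $R\supseteq\id_\zeta$ have sources in $\T_\xi$ and targets made of types in $\T_\zeta$. If $L^\xi$ simulates $K^\zeta$ along $R$, then $R$ is a $\zeta$-simulation.
\end{enumerate}
\end{lem}
\begin{proof}
Item (1) follows from coherence and Lemma \ref{lem:hier}(1). For (2), every instance of $\to^{R\circ R'}$ factors through a middle list, and matches compose. For (3), apply Lemma \ref{lem:sim} to $K^\xi$. Other stages are covered by Lemma \ref{lem:hier}(1), after using coherence to erase the blocks with empty target.
\end{proof}

\section{Consistency results}\label{sec:consistency}

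Throughout this section, $V=L$ and $\lambda\geq\aleph_2$ is regular. Besides GCH, we use only the ladder system provided by Lemma \ref{lem:ladder}.

\begin{fact}[Jensen's global square; see {\cite[Chapter VI]{Dev}}]
There are clubs $D_\eta\subseteq\eta$ with $\otp(D_\eta)<\eta$, for the singular limit ordinals $\eta>\omega_1$, with the following property. If $\bar\eta>\omega_1$ is a limit point of $D_\eta$, then $\bar\eta$ is singular and $D_{\bar\eta}=D_\eta\cap\bar\eta$.
\end{fact}

\begin{lem}\label{lem:ladder}
There are countable cofinal sets $C_\eta\subseteq\eta$, for $\eta<\lambda$ of cofinality $\omega$, such that stationarily many $a\in[\lambda]^{\aleph_0}$ are \emph{good}: $a\cap C_\eta$ is cofinal in $\eta$ for every limit point $\eta$ of $a$.
\end{lem}
\begin{proof}
Take the $<_L$-least square sequence below $\lambda$, and let $d_\eta$ be the increasing enumeration of $D_\eta$. For $\eta<\omega_1$, put $C_\eta=\eta$. For $\eta>\omega_1$, look for the least $\beta\in(\eta,\lambda)$ such that the ordinals below $\eta$ which are definable in $L_\beta$ without parameters are cofinal in $\eta$. Let $E_\eta$ be this set of ordinals, or $\emptyset$ if there is no such $\beta$. Define recursively
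\[
C_\eta=E_\eta\cup d_\eta[C_{\otp(D_\eta)}].
\]

Suppose the good sets are not stationary. Let $F\colon\lambda^{<\omega}\to\lambda$ be $<_L$-least such that no good set is closed under $F$. Put $\theta=\lambda^{++}$, and let $N\prec L_\theta$ consist of the elements definable in $L_\theta$ without parameters. It contains $\lambda$, $F$ and both sequences. We reach a contradiction by showing that $N\cap C_\eta$ is cofinal in $\eta$, by induction on the limit points $\eta$ of $N\cap\lambda$.

This is clear if $\eta<\omega_1$. It is also clear if $\eta\in N$, since then $C_\eta\subseteq N$. Otherwise let $\delta$ be the least ordinal in $N$ above $\eta$. It has uncountable cofinality.

Suppose $\delta$ is singular. Then $o=\otp(D_\delta)$ belongs to $N\cap\delta$, so $o<\eta$. The set $d_\delta[N\cap o]\subseteq N$ is cofinal in $\eta$. Hence $D_\eta=D_\delta\cap\eta$, and its order type is $\eta'=\sup(N\cap o)<\eta$. By the induction hypothesis, $d_\delta[N\cap C_{\eta'}]$ is a cofinal subset of $\eta$ contained in $N\cap C_\eta$.

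Suppose $\delta$ is regular. Let $H$ be the Skolem hull of $\eta$ in $L_\theta$. For each $\gamma\in N\cap\delta$, the values below $\delta$ of a definable function on $\gamma^{<\omega}$ have a bound in $N\cap\delta$. Thus $H\cap\delta=\eta$. So $H$ collapses to some $L_\beta$ with $\beta<\lambda$, in which $\eta$ is regular and uncountable, and whose definable ordinals below $\eta$ form the set $N\cap\eta$. No smaller $\beta$ is as in the definition of $E_\eta$, since otherwise $\eta$ would have countable cofinality in $L_\beta$. Hence $E_\eta=N\cap\eta$.
\end{proof}

Fix these sets, and put $C_{\beta+1}=\{\beta\}$. We now place lists on sets of ordinals. A list \emph{on} a countable set $a\subseteq\lambda$ is a list of length $\otp(a)$, whose length we identify with $a$. It divides $a$ into \emph{typed blocks} $(b,J)$. When two lists are placed on sets $a\subseteq a'$, the map $e$ is always the inclusion, and we omit it. Put $\eta(b)=\sup\{\beta+1:\beta\in b\}$.

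\begin{defi}
A countable family $\A$ of typed blocks is \emph{tame} if the following holds for all $(b,J)\in\A$ and $\gamma<\eta(b)$. For most words from $J$, all output blocks belong to $\A$, and the head of the last one belongs to $C_{\eta(b)}\setminus\gamma$. A typed block is \emph{tame} if it belongs to a tame family.
\end{defi}

Every block $(\{\beta\},\bullet)$ is tame, and a countable union of tame families is tame.

\begin{lem}\label{lem:tame}
\begin{enumerate}
\item Let $\A$ be a countable family with types in $\T_\xi$. If the defining property of tameness holds for $L^\xi$-most words, then $\A$ is tame.
\item Let $\A$ be tame, and let some of its members be called \emph{bad}. Suppose that for each bad block, the last output block of most words is not bad. Then most words from any list of $\A$-blocks have no bad output block.
\item If $s$ is a list of tame blocks on $a$ and $\beta\in a$, then $\beta$ is a head of $w^+$ for most $w$.
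\end{enumerate}
\end{lem}
\begin{proof}
(1) Apply Lemma \ref{lem:inv}. Here $Y_0$ consists of the words with output blocks in $\A$, and $Y_1$ consists of those members of $Y_0$ whose last head is in $C_{\eta(b)}\setminus\gamma$. Both are $L^\xi$-stable by coherence.

(2) Otherwise, Lemma \ref{lem:stable} gives a nonempty $K^\xi$-stable set $Y$ of words, each of which has its output blocks in $\A$ and has a bad one. Choose $w\in Y$ so that the cut $\alpha$ at the end of its last bad output block is least possible. For $K^\xi_\alpha$-most $v$ we have $wv\in Y$. By coherence, the last block of $v^+$ below $\alpha$ is not bad for most such $v$, while the later blocks are unchanged. This contradicts the minimality of $\alpha$.

(3) Apply (2), calling a block bad if it contains $\beta$ but has a different head.
\end{proof}

\begin{defi}
\begin{enumerate}
\item A \emph{state} is a tuple $z=(a,\xi,h,s)$. Here $a\subseteq\lambda$ is countable, $\xi<\omega_1$ is the \emph{height}, $h\colon a\cup U_\xi\to[\omega]^{<\omega}$, and $s$ is a $\T_\xi$-list on $a$ whose blocks are tame. ``Most words from $z$'' refers to $K^\xi(s)$.
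\item For a word $w$, put $zw=(a,\xi,h\oplus w,w^+)$, where $(h\oplus w)(i)=h(i)\cup w(i)$.
\item $(a',\xi',h',s')$ \emph{refines} $(a,\xi,h,s)$ if $a'\supseteq a$, $\xi'\geq\xi$, the function $h'$ extends $h$, and $s'\leq_\xi s$. The refinement is \emph{strict} if every head of $s$ is a head of $s'$. These notions make sense without tameness.
\item A \emph{condition} is a nonempty countable set $p$ of states such that, for each $z\in p$, we have $zw\in p$ for most $w$. We write $z\models p$ if $z$ refines a member of $p$. The poset $\PP$ consists of all conditions, with $q\leq p$ if $z\models p$ for every $z\in q$.
\item For a generic filter $G$ and a coordinate $i\in\lambda\cup\{\su_\zeta:\zeta<\omega_1\}$, let $x_i$ be the set of $n$ such that, for some $p\in G$, every state in $p$ satisfies $n\in h(i)$.
\end{enumerate}
\end{defi}

Refinement is transitive by Lemma \ref{lem:simulations}. We can refine a state by raising its height, or by inserting a new coordinate $\beta$ as a block of type $\bullet$, provided that $\beta$ lies between blocks or at either end. In both cases we extend $h$ by empty sets.

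\begin{lem}\label{lem:basic}
Let $z$ be a state.
\begin{enumerate}
\item If $z\models p$, then for most $w$, $zw$ is a state which strictly refines a member of $p$.
\item If $z\models p_i$ for $i<k$, and $Y$ is a large set of words from $z$, then some condition $q\subseteq\{zw:w\in Y\}$ lies below all the $p_i$.
\item If $D\subseteq\PP$ is dense, then for most $w$, $zw$ has a strict refinement which belongs to a condition in $D$.
\end{enumerate}
\end{lem}
\begin{proof}
Item (1) is immediate from the definition of a simulation. For (2), fix a tame family containing the blocks of $z$. Shrink $Y$ so that all $w\in Y$ have their output blocks in this family and satisfy $zw\models p_i$ for $i<k$. Then pass to a large stable subset.

If (3) fails, then (2) gives a condition $p$ none of whose states has such a refinement. Take $q\leq p$ in $D$ and $y\in q$. For most $w$, the state $yw$ belongs to $q$ and strictly refines a member of $p$. This is a contradiction.
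\end{proof}

\begin{lem}\label{lem:tower}
$\PP$ forces that every $x_i$ is infinite, and that $x_{\beta'}\subseteq^*x_\beta$ for $\beta<\beta'<\lambda$.
\end{lem}
\begin{proof}
Let $z\models p$ and $\beta<\lambda$. By Lemma \ref{lem:tame}(3), a typical word makes $\min(a\setminus\beta)$ a head, if this minimum exists. After that we can insert $\beta$, if it is missing. Thus some state $z'\models p$ has any prescribed finitely many ordinals as heads, and has arbitrarily large height. Now apply Lemma \ref{lem:basic}(2) to the large sets in Lemma \ref{lem:hier}(2).
\end{proof}

\begin{thm}\label{thm:cc}
$\PP$ has the $\aleph_2$-chain condition.
\end{thm}
\begin{proof}
Let $E\subseteq\PP$ have size $\aleph_2$. By CH, take $M\prec H(\chi)$ of size $\aleph_1$, for a large regular $\chi$, which is closed under $\omega$-sequences and contains $E$ and all the objects fixed so far. Then $M$ contains every type. Choose $p^2\in E\setminus M$ and $z^2=(a^2,\xi,h^2,s)\in p^2$.

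\textit{Reflection.} For $\gamma\in a^2$, let $\gamma^*$ be the least ordinal of $M$ which is $\geq\gamma$. Divide $a^2$ into convex \emph{pieces}. The \emph{root} $a^2\cap M$ is divided into singletons. The remaining points are grouped into \emph{tail pieces} according to the value of $\gamma^*$. The set $d=\{\gamma^*:\gamma\in a^2\}$ belongs to $M$. If $\gamma\notin M$, then $\gamma^*$ has uncountable cofinality, so $\sup(d\cap\gamma^*)\in M\cap\gamma^*$, and hence $\sup(d\cap\gamma^*)<\gamma$.

By elementarity there are $p^1\in E\cap M$ and $z^1=(a^1,\xi,h^1,s)\in p^1$ with the following properties. The order isomorphism $f\colon a^2\to a^1$ fixes the root; it carries $h^2$ to $h^1$, with side coordinates fixed; and
\[
\sup(d\cap\gamma^*)<f(\gamma)<\gamma^*\quad\text{for }\gamma\in a^2\setminus M.
\]
Since $a^1\subseteq M$, the order of $a^1\cup a^2$ is obtained from that of $a^2$ by inserting a copy $f[X]$ immediately before each tail piece $X$. We show that $p^1$ and $p^2$ are compatible.

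\textit{Separating the pieces.} Take tame families $\A^1$ and $\A^2$, with types in $\T_\xi$, which contain the blocks of $z^1$ and $z^2$. Let $\A$ consist of the $(b,J)\in\A^2$ such that $b$ is an interval of $a^2$ and $(f[b],J)\in\A^1$. This family is tame. Call a member of $\A$ \emph{separated} if it lies inside a tail piece, or if it is a union of pieces and its head is in the root.

We claim that for each $(b,J)\in\A$, the last output block of most words is separated. This follows directly from tameness if a final segment of $b$ lies in one piece. Otherwise $\eta=\eta(b)$ equals $\sup\{\gamma^*:\gamma\in b\}$, so $\eta\in M$ and $C_\eta\subseteq M$. Then the last head is in the root, and the last block is a union of pieces. This proves the claim. By Lemma \ref{lem:tame}(2), most words from any list of $\A$-blocks have only separated output blocks. Replacing $z^1$ and $z^2$ by $z^1w$ and $z^2w$ for a typical $w$, we may assume that all blocks of $z^2$ are separated members of $\A$.

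\textit{Doubling.} For each separated $(b,J)\in\A$ with head in the root, introduce a new type $J_b$, placed on $b\cup f[b]$. Given a list $t$ of separated blocks on a union $c$ of pieces, define a list $\tilde t$ on $c\cup f[c]$ as follows. Replace each block $(b,J)$ with head in the root by $J_b$. On each tail piece not covered by these blocks, write the corresponding sublist twice, once on the copy and once on the piece itself.

Put $t_m(J_b)=J$. For a word $w$ from $J$ with separated output blocks, let $\rho_m(w)$ put $w(\gamma)$ into both $\gamma$ and $f(\gamma)$, and let its output be $\widetilde{w^+}$. This is a derived family at stage $\xi+1$, so we may regard the types $J_b$ as members of $\T_{\xi+1}$.

The new blocks, together with $\A^1\cup\A^2$, form a tame family by Lemma \ref{lem:tame}(1). Indeed, $\eta(b\cup f[b])=\eta(b)$, and doubling does not change the last head of an output.

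Let $R^1$ consist of $\id_\xi$ and the links from $J_b$ to $J$ given by the inclusions $f[b]\subseteq b\cup f[b]$. Define $R^2$ in the same way, using $b$ in place of $f[b]$. By the definition of $L^{\xi+1}$ and the coherence of $K^\xi$, the system $L^{\xi+1}$ simulates $K^\xi$ along $R^1$ and along $R^2$. The outputs are strictly related because each block $J_b$ begins in the root. By Lemma \ref{lem:simulations}(3), both sets are $\xi$-simulations.

Consequently $(a^1\cup a^2,\xi+1,h,\tilde s)$ refines $z^1$ and $z^2$, where $h$ extends $h^1\cup h^2$ by $h(\su_{\xi+1})=\emptyset$. By Lemma \ref{lem:basic}(2), $p^1$ and $p^2$ are compatible.
\end{proof}

To preserve $\aleph_1$, we use derived families whose lists $t_m(J)$ vary with $m$. Call a countable $N\prec H(\chi)$ \emph{good} if it contains all the objects fixed so far and $N\cap\lambda$ is good. By Lemma \ref{lem:ladder}, the good models form a stationary set.

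\begin{mainlem}\label{lem:main}
Let $N$ be good and $p\in\PP\cap N$. There is $p^*\leq p$ with the following property. For every $\tau\in p^*$ and every dense $D\in N$, for most $w$ there is $q\in D\cap N$ with $\tau w\models q$. In particular, $p^*$ is $N$-generic.
\end{mainlem}
\begin{proof}
Take a state $z=(a,\zeta_0,h_0,s)\in N$ with $z\models p$ and $0\in a$. We will choose ordinals $\zeta_0\leq\zeta_1\leq\cdots$ in $N\cap\omega_1$.

A \emph{cell born at stage} $l$ is a tuple $c=(b,J,\delta,l)\in N$, where $(b,J)$ is a tame block, $J\in\T_{\zeta_l}$ and $b\subseteq\delta\leq\lambda$. Its \emph{interval} is $[\min b,\delta)$, its \emph{head} is $\min b$, and its \emph{support} is $a_c=N\cap[\min b,\delta)$. A \emph{row} is a finite sequence of cells whose intervals partition $\lambda$ in increasing order.

\textit{Step 1: the recursion.} Along with the $\zeta_m$, we construct the following objects.
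\begin{itemize}
\item An increasing sequence of countable functions $h_m\in N$, which assign finite subsets of $\omega$ to coordinates.
\item A $\zeta_m$-simulation $R_m$ for each $m$.
\item For each cell $c=(b,J,\delta,l)$ and each $m\geq l$, a $\T_{\zeta_m}$-list $t_m(c)$ of tame blocks, placed on a subset of $a_c$ which belongs to $N$. We start with $t_l(c)=J$ on $b$. The underlying sets increase with $m$, and $t_{m+1}(c)\to^{R_m}t_m(c)$.
\end{itemize}
For a row $\vec c$, let $t_m(\vec c)$ be the concatenation of the lists of its cells.

A \emph{task} is a triple $(\vec c,f,D)$, where $\vec c$ is a row, $f\in N$ is a finite set of pairs of a coordinate and an integer, and $D\in N$ is dense. By bookkeeping, every task is considered at infinitely many stages.

Let $(\vec c,f,D)$ be considered at stage $m$. Suppose that its cells are already born and that the coordinates of $f$ lie in $\dom(h_m)$. Suppose further that some state $y=(a',\xi',h',s')$ in some $q\in D$ satisfies
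\begin{equation}\label{eq:task}
h'\supseteq h_m\oplus f,\qquad s'\leq_{\zeta_m}t_m(\vec c),\qquad\text{the heads of the cells in $\vec c$ are heads of }s'.
\end{equation}
Then choose such $y$ and $q$ in $N$, and let $R_m$ be a simulation witnessing \eqref{eq:task}. For each cell $c$ of $\vec c$, replace $t_m(c)$ by the part of $s'$ in the interval of $c$. Extend $h_m$ by the values of $h'$ outside $\dom(h_m)$, and put $\zeta_{m+1}=\max\{\zeta_m,\xi'\}$. If the suppositions fail, change nothing, and put $R_m=\id_{\zeta_m}$ and $\zeta_{m+1}=\zeta_m$.

In either case, we finish the stage as follows. Let $c$ be a cell already born whose current list lies on a set $b'$ with $\eta(b')<\eta(a_c)$. Append to this list a block of type $\bullet$ at a point of $a_c\cap C_{\eta(a_c)}$ above $b'$. This is possible since $N$ is good. Choose these points to be cofinal in $\eta(a_c)$ if infinitely many are appended. The resulting lists are the $t_{m+1}(c)$. Finally, add the $m$-th coordinate of $N$ to the domain of the function, with value $\emptyset$, if it is missing. The result is $h_{m+1}$.

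\textit{Step 2: the cells become types.} Put $\xi^*=(N\cap\omega_1)+1$. Regard each cell $c$ as a new type, placed on $a_c$, with the lists $t_m(c)$ just constructed. For most words $w$ from $t_m(c)$, the output blocks are tame, belong to $N$, and have types in $\T_{\zeta_m}$. This is because each tame block in $N$ lies in a tame family which is an element, hence a subset, of $N$.

For such $w$, let $\rho_m(w)$ have the same content as $w$. Its output is obtained by replacing each block $(b',J')$ of $w^+$ by the cell $(b',J',\delta',m)$. Here $\delta'$ is the next head of $w^+$, or the right endpoint of the interval of $c$ if there is no next head. This is a derived family at stage $\xi^*$, so we regard the cells as members of $\T_{\xi^*}$.

The cells form a tame family by Lemma \ref{lem:tame}(1). Indeed, let $\eta=\eta(a_c)$ and $\gamma<\eta$. For all large $m$, the last block of $t_m(c)$ is either a tame block cofinal in $\eta$ or a singleton in $C_\eta\setminus\gamma$. In both cases the last head of a typical output is in $C_\eta\setminus\gamma$.

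\textit{Step 3: each cell simulates its lists.} Fix $k$. Put $R_{k,k}=\id_{\zeta_k}$ and $R_{k,m+1}=R_{k,m}\circ R_m$; these are $\zeta_k$-simulations. For $J\in\T_{\zeta_m}$, recall that $t_m(J)=J$.

Let $R^*_k$ consist of the links $(J,e,t)$ with the following property. For some $m\geq k$, $J$ is a cell born by stage $m$ or a member of $\T_{\zeta_m}$, the range of $e$ lies in the set underlying $t_m(J)$, and $t_m(J)\to^{R_{k,m}}_et$. The same then holds for all larger $m$.

We claim that $R_k^*$ is a $\zeta_k$-simulation. Let $s'\to^{R^*_k}t$ and $Y\in K^{\zeta_k}(t)$. By coherence, we may assume that no block of $s'$ has empty target. For all large $m$ we have $t_m(s')\to^{R_{k,m}}t$. So most words $w$ from $t_m(s')$ have outputs in $\T_{\zeta_m}$ and match some $v\in Y$ along $R_{k,m}$. Applying $\rho_m$ preserves the content and the heads. It replaces each output block $J'$ by a type $J''$ with $t_m(J'')=J'$. Hence $\rho_m(w)$ matches $v$ along $R^*_k$. Thus $L^{\xi^*}$ simulates $K^{\zeta_k}$ along $R_k^*$, and Lemma \ref{lem:simulations}(3) proves the claim. In particular,
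\begin{equation}\label{eq:row}
\vec c\leq_{\zeta_k}t_k(\vec c)\quad\text{for every row $\vec c$ whose cells are born by stage $k$.}
\end{equation}

\textit{Step 4: the condition.} Let $h^*$ be $\bigcup_mh_m$, extended by empty sets to the rest of $U_{\xi^*}$. Let $\vec c_0$ be the row of cells born at stage $0$ which come from the blocks of $z$. By \eqref{eq:row}, the state $z^*=(N\cap\lambda,\xi^*,h^*,\vec c_0)$ refines $z$. The outputs of most words from $z^*$ are rows, by Lemma \ref{lem:inv}. So Lemma \ref{lem:basic}(2) gives $p^*\leq p$ consisting of states $z^*w$ whose lists are rows.

Let $\tau=z^*w\in p^*$ have list $\vec c$, and let $f$ be the part of the content of $w$ which lies in $N$. Suppose that $\tau$ has a strict refinement $y$ belonging to a condition in a dense set $D\in N$. Take a sufficiently late stage $m$ at which $(\vec c,f,D)$ is considered. By \eqref{eq:row} and transitivity, $y$ satisfies \eqref{eq:task}. Hence at stage $m$ we chose some $y'\in q\in D\cap N$ satisfying \eqref{eq:task}. The list $t_{m+1}(\vec c)$ is the list of $y'$ with some blocks inserted. So \eqref{eq:row} for $k=m+1$ and the definition of $h_{m+1}$ show that $\tau$ refines $y'$. Thus $\tau\models q$.

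By Lemma \ref{lem:basic}(3), the previous paragraph applies to $\tau w$ for every $\tau\in p^*$ and most $w$. This gives the stated property. Finally, let $r\leq p^*$ and $y\in r$. For most $w'$, the state $yw'$ belongs to $r$ and refines such a $\tau w$. By Lemma \ref{lem:basic}(2), $r$ is compatible with a member of $D\cap N$.
\end{proof}

\begin{lem}\label{lem:unsplit}
$\PP$ forces that for every $A\subseteq\omega$ there are $\beta<\lambda$ and $\zeta<\omega_1$ such that $A$ splits neither $x_\beta$ nor $x_{\su_\zeta}$.
\end{lem}
\begin{proof}
Let $p\in\PP$, and let $\dot A$ be a name for the characteristic function of such a set. Take a good $N$ containing both, and let $p^*$ be given by Main Lemma \ref{lem:main}. Fix $z=(a,\zeta,h,s)\in p^*$, and put $K=K^\zeta$.

For a word $w$ from $s$, let $f_n(w)=1$ if for $K$-most $v$ there is $q\in N$ with $zwv\models q$ and $q\Vdash\dot A(n)=1$. Otherwise let $f_n(w)=0$. By (N1),
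\begin{equation}\label{eq:harm}
f_n(wv)=f_n(w)\quad\text{for every cut $\gamma$ of $w^+$ and $K_\gamma$-most $v$.}
\end{equation}
We also have:
\begin{equation}\label{eq:read}
\text{if $zw\in p^*$, a state of $r$ refines $zw$, and $r$ decides $\dot A(n)$, then $r\Vdash\dot A(n)=f_n(w)$.}
\end{equation}
Indeed, by the Main Lemma, for most $v$ the state $zwv$ refines a state of some $q\in N$ which forces $\dot A(n)=f_n(w)$. A typical extension of the given state of $r$ refines such a $zwv$. So $r$ is compatible with such a $q$.

\textit{The tower.} Choose $\beta>\sup a$, and obtain $z'$ from $z$ by appending $(\{\beta\},\bullet)$. By legality and coherence, there is $\varepsilon<2$ such that most words $w$ from $z'$ satisfy
\[
z(w\on a)\in p^*\quad\text{and}\quad f_n(w\on a)=\varepsilon\ \text{ for all }n\in w(\beta).
\]
Let $q\leq p^*$ consist of states $z'w$ for such words $w$. Suppose $r\leq q$ decides $\dot A(n)$ and all states of $r$ have $n$ in coordinate $\beta$. Then a state of $r$ refines some $z'w\in q$ with $n\in w(\beta)$. By \eqref{eq:read}, $r\Vdash\dot A(n)=\varepsilon$. Hence $q$ forces that $\dot A$ is constant on $x_\beta$.

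\textit{The side coordinates.} Put $g(w)=\lim_{n\to\W}f_n(w)$. By Lemma \ref{lem:stable}, there are $\varepsilon<2$ and a $K$-stable $Y\in K(s)$ such that $zw\in p^*$ and $g(w)=\varepsilon$ for all $w\in Y$. Fix $w_0\in Y$, and obtain $z'$ from $zw_0$ by raising its height to $\zeta+1$. For a word $w$ from $z'$, let $w^\circ$ be the result of erasing $\su_{\zeta+1}$. Consider
\[
Y'=\{w:\ w_0w^\circ\in Y,\text{ and }f_n(w_0w^\circ)=\varepsilon\text{ for all }n\in w(\su_{\zeta+1})\}.
\]

This set contains the empty word, and we claim that it is $L^{\zeta+1}$-stable. On $\T_\zeta$-lists, an $L^{\zeta+1}_\gamma$-typical word is a $K_\gamma$-typical word $v$, followed by putting a $\W$-typical $n$ into $\su_{\zeta+1}$. Given $w\in Y'$, we have $w_0w^\circ v\in Y$ by stability. The finitely many earlier integers keep their values by \eqref{eq:harm}. The new integer has value $g(w_0w^\circ v)=\varepsilon$. This proves the claim.

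By Lemma \ref{lem:inv}, $Y'$ is $K^{\zeta+1}$-large. Take $q\leq p^*$ consisting of states $z'w$ with $w\in Y'$. Each $z'w$ refines $zw_0w^\circ\in p^*$. As before, \eqref{eq:read} shows that $q$ forces $\dot A$ to be constant on $x_{\su_{\zeta+1}}$.

Each of the two conclusions is therefore forced by a dense set of conditions.
\end{proof}

\begin{thm}\label{thm:main}
$\PP$ preserves all cardinals and cofinalities. It forces $\frakb=\frakr=\fraku=\aleph_1$ and $\fraks=\frakd=\frakc=\lambda$, and that there are a simple $P_{\aleph_1}$-point and a simple $P_\lambda$-point.
\end{thm}
\begin{proof}
Since good models form a stationary set, Main Lemma \ref{lem:main} shows that $\aleph_1$ is preserved. Theorem \ref{thm:cc} takes care of the larger cardinals and cofinalities. As $|\PP|=\lambda^{\aleph_0}=\lambda$, counting names gives $\frakc\leq\lambda^{\aleph_1}=\lambda$.

Work in the extension. By Lemmas \ref{lem:tower} and \ref{lem:unsplit}, the sequence $\langle x_\beta:\beta<\lambda\rangle$ generates an ultrafilter, which is a simple $P_\lambda$-point. Given fewer than $\lambda$ subsets of $\omega$, regularity yields a single $x_\beta$ which none of them splits. So $\fraks\geq\lambda$, and hence $\fraks=\frakd=\frakc=\lambda$.

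By the same two lemmas, no set splits all the infinite sets $x_{\su_\zeta}$ for $\zeta<\omega_1$. So $\frakr=\aleph_1$, and hence $\frakb=\aleph_1$. Aubrey \cite{Aub} proved that $\frakr<\frakd$ implies $\fraku=\frakr$. Thus some ultrafilter is generated by $\aleph_1$ sets. A non-principal ultrafilter generated by fewer than $\frakd$ sets is a P-point \cite{Ket}, so this one is a simple $P_{\aleph_1}$-point.
\end{proof}

Finally, we return to the games. In \cite{CGHY}, $\sIstar$ is the bounding number of two relational systems $\mathbf R^*$ and $\mathbf R^*_\infty$, and $\sIwstar$ is the bounding number of $\mathbf R^{**}$ and $\mathbf R^{**}_\infty$. The dominating number of each system is the least number of admissible strategies of Player I needed to defeat all plays of Player II. It is shown there that a strategy defeats only a null set of plays, and that $\frakd(\mathbf R^*_\infty)$ is the largest of the four dominating numbers.

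\begin{cor}\label{cor:games}
$\PP$ forces the following.
\begin{enumerate}
\item $\sI=\sIstar=\sIwstar=\lambda$, while $\frakd(\mathbf R^*)=\frakd(\mathbf R^{**})=\frakd(\mathbf R^*_\infty)=\frakd(\mathbf R^{**}_\infty)=\aleph_1$.
\item There are exactly two near-coherence classes of non-principal ultrafilters on $\omega$.
\end{enumerate}
\end{cor}
\begin{proof}
(1) The first three numbers lie between $\fraks$ and $\frakc$. The other four are uncountable by the remark on null sets. The strategy which plays a fixed infinite set $x$, regardless of the opponent's moves, is admissible for $\mathbf R^*_\infty$. It defeats every play which does not split $x$. Hence $\frakd(\mathbf R^*_\infty)\leq\frakr=\aleph_1$.

(2) Blass and Mildenberger \cite{BM} proved that there are at most two classes if $\frakr<\fraks$. A finite-to-one image of a simple $P_\kappa$-point is again a simple $P_\kappa$-point, and $\kappa$ is determined by the ultrafilter. So our two simple P-points are not nearly coherent.
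\end{proof}

\section{Questions and discussions}\label{sec:que}

Our construction controls only the larger of the two numbers.

\begin{question}
Is $\aleph_1<\frakr<\fraks$ consistent?
\end{question}

With more than $\aleph_1$ side coordinates, the hierarchy would have more than $\aleph_1$ types. The reflection in Theorem \ref{thm:cc} would then no longer produce two states with the same list.

\begin{question}
Is it consistent that $\frakc>\aleph_2$ and that any two non-principal ultrafilters on $\omega$ are nearly coherent?
\end{question}

By Corollary \ref{cor:games}, two classes are compatible with a large continuum.

\begin{question}
Is $\frakr<\fraks<\sIwstar$ consistent?
\end{question}

This constellation requires $\frakc\geq\aleph_3$, so it is beyond the reach of countable support iterations. In our model, $\fraks$ already equals $\frakc$.

\begin{question}
Does CH suffice to find, for each regular $\lambda\geq\aleph_2$, a cardinal-preserving poset which forces $\frakr=\aleph_1$ and $\fraks\geq\lambda$?
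\end{question}

The ladders from Lemma \ref{lem:ladder} are needed to separate the pieces in Theorem \ref{thm:cc}. We do not know whether they can be avoided.

\begin{thebibliography}{99}
\bibitem{Aub} J. Aubrey, Combinatorics for the dominating and unsplitting numbers, \emph{J. Symbolic Logic} 69 (2004), 482--498.
\bibitem{Bla} A. Blass, Combinatorial cardinal characteristics of the continuum, in \emph{Handbook of Set Theory}, Springer, 2010, 395--489.
\bibitem{BM} A. Blass and H. Mildenberger, On the cofinality of ultrapowers, \emph{J. Symbolic Logic} 64 (1999), 727--736.
\bibitem{BS87} A. Blass and S. Shelah, There may be simple $P_{\aleph_1}$- and $P_{\aleph_2}$-points and the Rudin--Keisler ordering may be downward directed, \emph{Ann. Pure Appl. Logic} 33 (1987), 213--243.
\bibitem{BS89} A. Blass and S. Shelah, Ultrafilters with small generating sets, \emph{Israel J. Math.} 65 (1989), 259--271.
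\bibitem{BrM} C. Br\"auninger and H. Mildenberger, A simple $P_{\aleph_1}$-point and a simple $P_{\aleph_2}$-point, \emph{J. Symbolic Logic} (2023).
\bibitem{CGHY} J. A. Cruz Chapital, T. Goto, Y. Hayashi and T. Yamazoe, Game-theoretic variants of splitting number, arXiv:2412.19556.
\bibitem{Dev} K. J. Devlin, \emph{Constructibility}, Springer, 1984.
\bibitem{Gow} W. T. Gowers, Lipschitz functions on classical spaces, \emph{European J. Combin.} 13 (1992), 141--151.
\bibitem{HS} N. Hindman and D. Strauss, \emph{Algebra in the Stone--\v{C}ech Compactification}, 2nd ed., de Gruyter, 2012.
\bibitem{Ket} J. Ketonen, On the existence of P-points in the Stone--\v{C}ech compactification of integers, \emph{Fund. Math.} 92 (1976), 91--94.
\bibitem{Lup} M. Lupini, Gowers' Ramsey theorem for generalized tetris operations, \emph{J. Combin. Theory Ser. A} 149 (2017), 101--114.
\bibitem{She} S. Shelah, \emph{Proper and Improper Forcing}, 2nd ed., Springer, 1998.
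\bibitem{Yam} T. Yamazoe, Evasion numbers via zero-prediction, arXiv:2605.26611.
\end{thebibliography}

\end{document}
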